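\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Hc}{H_{\mathrm{c}}}
\newcommand{\mc}{\mathcal}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Disjointness of Deligne--Lusztig cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the conjugacy classes of an irreducible Weyl group whose Deligne--Lusztig varieties of minimal dimension have mutually disjoint cohomology groups. It follows that a conjecture of Lusztig on positive conjugacy classes holds in type $A$ and in the exceptional types, and fails in type $B_6$. We also show that every positive class is elliptic.
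\end{abstract}

\section{Introduction}

In \cite{LusCox}, Lusztig shows that the cohomology groups of the Deligne--Lusztig variety of a Coxeter element are mutually disjoint. The same property for regular elements is part of conjectures of Brou\'e, Malle and Michel (\cite{BrMa}, \cite{BrMi}). See \cite{DMR} and \cite{BDR} for work on these conjectures. In \cite{LusPos}, Lusztig enlarges the set of regular elliptic classes to that of positive classes, and conjectures that positivity characterizes a disjointness between even and odd degrees. In this paper we find all the classes with these disjointness properties.

Let $G$ be a split connected reductive group over a finite field, with Frobenius map $F$ and irreducible Weyl group $W$. For $w\in W$, let $|w|$ be its length and $X_w$ its Deligne--Lusztig variety. Cohomology has coefficients in $\Ql$, where $\ell$ is not the characteristic. For a conjugacy class $C$ of $W$, let $C_{\min}$ be the set of its elements of minimal length. We view $E\in\Irr W$ also as a module over the Iwahori--Hecke algebra with indeterminate parameter $q=v^2$, and put
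\[
 N^w=\sum_{E\in\Irr W}\tr(T_w,E)^2\in\mathbb{Z}[q].
\]
A class $C\neq\{1\}$ is called positive if $N^w$ has non-negative coefficients for $w\in C_{\min}$.

We introduce saturated classes in Definition \ref{defn:sat}. They are the elliptic classes for which certain successive eigenspaces are as large as possible. In type $B$, an elliptic class is saturated exactly when each cycle is longer than all the strictly shorter cycles together.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $C\neq\{1\}$ and $w\in C_{\min}$. The following are equivalent.
\begin{enumerate}
\item[(1)] The $G^F$-modules $\Hc^i(X_w)$ and $\Hc^{i'}(X_w)$ are disjoint if $i\neq i'$.
\item[(2)] They are disjoint if $i\not\equiv i' \bmod 2$.
\item[(3)] The module $\Hc^i(X_w)$ and the dual of $\Hc^{i'}(X_w)$ are disjoint if $i\not\equiv i' \bmod 2$.
\item[(4)] The class $C$ is saturated.
\end{enumerate}
\end{thm}

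In \cite[\S 7]{LusPos}, Lusztig observes that (3) implies positivity, conjectures the converse, and expects (2) for positive classes as well. Theorem \ref{thm:intro} decides this conjecture.

\begin{cor}[Corollary \ref{cor:conj}]
In types $A$, $E$, $F$ and $G$, every positive class satisfies (1), (2) and (3). In type $B_6$, the class with negative cycles of lengths $1,1,1,3$ is positive and satisfies none of them.
\end{cor}

In Theorem \ref{thm:ell} we show that every positive class is elliptic, as expected in \cite[\S 4]{LusPos}. For the exceptional types we use the list of positive classes computed there. The implication from (4) to (1) does not use this list, and its proof is the same in all types.

For regular classes, (1) is a case of the conjectures in \cite{BrMa} and \cite{BrMi}. Our argument covers that case, but we claim no priority for it. Our contribution is the extension to all saturated classes, the converse, and the consequences for positive classes.

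The main step towards (1) is Proposition \ref{prop:wronskian}. We stratify a product of two flag varieties by relative position, as in the proof of the orthogonality relations in \cite{DL}. The contribution of each stratum is controlled by closed walks on $W$. We show that a Wronskian can only increase along a walk, which excludes all closed walks but the obvious ones. The converse is proved in Section \ref{sec:parity} by comparing different weights inside a single family of unipotent representations.

\section{Saturated classes}\label{sec:sat}

Let $V$ be the real reflection representation of $W$, and $\Sigma\subset V$ the root system. We extend an invariant inner product $\pr{\ }{\ }$ bilinearly to $V\otimes\mathbb{C}$. Let $c\in W$ be elliptic, that is, without eigenvalue $1$ on $V$.

Following He--Nie \cite{HeNie}, we attach to $c$ a chain of $c$-stable subsystems
\[
 \Sigma=\Sigma_0\supsetneq\Sigma_1\supsetneq\cdots\supsetneq\Sigma_r=\emptyset .
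\]
We write $V_j$ for the span of $\Sigma_j$ and $W_j$ for its Weyl group. If $\Sigma_{j-1}\neq\emptyset$, let $\theta_j\in(0,\pi]$ be minimal such that $\zeta_j=e^{\sqrt{-1}\theta_j}$ is an eigenvalue of $c$ on $V_{j-1}$. Let $U_j\subset V_{j-1}\otimes\mathbb{C}$ be the $\zeta_j$-eigenspace. Then $\Sigma_j$ is the set of roots in $\Sigma_{j-1}$ orthogonal to $U_j$. The roots in $\Sigma_{j-1}\setminus\Sigma_j$ are said to have level $j$.

\begin{defn}\label{defn:sat}
A conjugacy class is saturated if its elements $c$ are elliptic and, for $1\leq j\leq r$, no element of $W_jc$ has the eigenvalue $\zeta_j$ on $V_j$.
\end{defn}

Let $\Phi_d$ be the $d$-th cyclotomic polynomial. By \cite[\S 4]{LusPos}, the positive classes in the exceptional types are the regular elliptic classes and the classes with the following characteristic polynomials:
\begin{equation}\label{eq:list}
\begin{aligned}
 E_7&:\ \Phi_{12}\Phi_6\Phi_2,\ \ \Phi_{10}\Phi_6\Phi_2,\ \ \Phi_{10}\Phi_2^3,\ \ \Phi_8\Phi_4\Phi_2,\ \ \Phi_4^2\Phi_2^3,\\
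 E_8&:\ \Phi_{18}\Phi_6,\ \ \Phi_{18}\Phi_2^2,\ \ \Phi_9\Phi_3,\ \ \Phi_{14}\Phi_2^2 .
\end{aligned}
\end{equation}

\begin{lem}\label{lem:exc}
The regular elliptic classes and the classes in \eqref{eq:list} are saturated.
\end{lem}
\begin{proof}
If $c$ is regular elliptic of order $d$, then $\theta_1=2\pi/d$, and $U_1$ contains a regular vector by \cite[Theorem 4.2]{Spr} and Galois conjugation. Hence $\Sigma_1=\emptyset$.

For a class in \eqref{eq:list}, we have $\theta_1=2\pi/d$, where $\Phi_d$ is the first factor. The degrees of $E_7$ are $2,6,8,10,12,14,18$, and those of $E_8$ are $2,8,12,14,18,20,24,30$. In each case $\dim U_1$ is the number of degrees divisible by $d$. By \cite[Theorem 3.4]{Spr}, no element of $W$ has a $\zeta_1$-eigenspace of larger dimension. Since $W_1c$ acts on $U_1$ by $\zeta_1$, the condition holds for $j=1$.

The space $V_1$ is orthogonal to all Galois conjugates of $U_1$, so $\dim V_1\leq3$. Let $j\geq2$. If $\theta_j=\pi$, then $V_j=0$. Otherwise $\zeta_j$ is not real and $\dim V_j\leq1$. The condition holds in both cases.
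\end{proof}

An elliptic class of type $B_n$ or $D_n$ consists of signed permutations with only negative cycles. We record their lengths as $\lambda=(\lambda_1\leq\cdots\leq\lambda_k)$. In type $D_n$, the number $k$ is even.

\begin{lem}\label{lem:BD}
For a part $b$ of $\lambda$, let $h$ be the number of parts smaller than $b$, and $s$ their sum. The class $\lambda$ is saturated if and only if, for every part $b$, either $s<b$, or the type is $D$, $s=b$ and $h$ is even.
\end{lem}
\begin{proof}
Suppose that $\Sigma_{j-1}$ is non-empty and consists of the roots supported on the cycles of length at most $b$, where $b$ is a part. Then $\theta_j=\pi/b$, and $U_j$ has one basis vector for each cycle of length $b$. Up to signs, this vector has coordinates $1,\zeta_j,\ldots,\zeta_j^{b-1}$ on the cycle. So $\Sigma_j$ consists of the roots supported on the shorter cycles.

On these $s$ coordinates, $W_jc$ gives all signed permutations in type $B$. In type $D$ it gives those whose number of negative cycles is congruent to $h$ modulo $2$. A cycle with the eigenvalue $\zeta_j$ has length at least $b$, and a cycle of length $b$ has this eigenvalue exactly when it is negative. The claim follows.
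\end{proof}

We return to an arbitrary elliptic element $c$, and rotate its eigenvectors as in \cite{BrMi}. Choose $z_j\in U_j$ such that $\pr{\alpha}{\mathrm{Re}\,z_j}\neq0$ for all $\alpha$ of level $j$. We put
\[
 p_j(t)=\mathrm{Re}\bigl(e^{\sqrt{-1}\theta_jt}z_j\bigr),\qquad
 f_\alpha(t)=\pr{\alpha}{p_j(t)}\quad\text{for $\alpha$ of level $j$}.
\]
Then $p_j(t+1)=cp_j(t)$ and $\ddot p_j=-\theta_j^2p_j$. We call $t$ singular if some $f_\alpha$ vanishes at $t$. All these zeros are simple. If $t$ is not singular, let $A(t)$ be the chamber containing $\sum_j\varepsilon^jp_j(t)$ for small $\varepsilon>0$. A root $\alpha$ is positive on $A(t)$ exactly when $f_\alpha(t)>0$.

Replacing $c$ by a conjugate, we assume that $A(0)$ is the fundamental chamber $A$. For each singular $\tau\in(0,1)$, we choose a minimal gallery from the chamber just before $\tau$ to the chamber just after $\tau$. It crosses the walls with $f_\alpha(\tau)=0$. Together they form a gallery from $A$ to $A(1)=cA$, and so give an expression
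\begin{equation}\label{eq:word}
 c=s_1\cdots s_l
\end{equation}
in simple reflections. The next lemma is essentially contained in \cite{HeNie}. We prove it by the classical Sturm--Hurwitz argument.

\begin{lem}\label{lem:min}
The expression \eqref{eq:word} is reduced, and $c$ has minimal length in its class.
\end{lem}
\begin{proof}
Let $N$ be the order of $c$. For $\alpha$ of level $j$, put $\theta(\alpha)=\theta_j$. Then $f_\alpha$ has $N\theta(\alpha)/\pi$ zeros in $(0,N)$. Since $f_{c\alpha}(t+1)=f_\alpha(t)$, we get $l=\sum_{\alpha>0}\theta(\alpha)/\pi$.

The length of a conjugate of $c$ is the number of walls separating $y$ and $cy$ for some regular $y\in V$. Therefore it suffices to show that the cyclic sequence $a_k=\pr{\alpha}{c^ky}$, $k\in\mathbb{Z}/N$, has at least $N\theta(\alpha)/\pi$ sign changes.

Suppose that the sign changes occur just after $k_1,\ldots,k_{2m}$. The sequence $\prod_i\sin(\pi(k-k_i-1/2)/N)$ has the same sign changes, so it is not orthogonal to $(a_k)$. Its frequencies lie in $[0,2\pi m/N]$. Those of $(a_k)$ lie in $[\theta_j,\pi]$ if $\alpha$ has level $j$, because $\alpha\in V_{j-1}$. Hence $2\pi m/N\geq\theta(\alpha)$.
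\end{proof}

\section{Disjointness}\label{sec:disj}

Let $w=s_1\cdots s_l$ be a reduced expression. A shuffle is an interleaving of two copies of the sequence $(s_1,\ldots,s_l)$, called the left and the right copy.

\begin{defn}
A walk for a given shuffle is a sequence $x_0,\ldots,x_{2l}$ in $W$, with one step for each term of the shuffle, subject to the following rules.
\begin{enumerate}
\item At a left term $s$, we pass from $x$ to $sx$. If $sx<x$, we may instead stay at $x$.
\item At a right term $s$, we pass from $x$ to $xs$. If $xs>x$, we may instead stay at $x$.
\end{enumerate}
The walk is closed if $x_{2l}=x_0$.
\end{defn}

\begin{prop}\label{prop:geom}
Assume that there is a shuffle for which no closed walk has a stay. Then the $G^F$-modules $\Hc^i(X_w)$ are mutually disjoint.
\end{prop}
\begin{proof}
Let $\mc{B}$ be the flag variety, and $j_x\colon O(x)\to\mc{B}^2$ the $G$-orbit indexed by $x\in W$. We put $\Delta_x=j_{x!}\Ql[|x|]$ and $\nabla_x=Rj_{x*}\Ql[|x|]$, and ignore Tate twists. For the convolution on $\mc{B}^2$, we have $\Delta_x*\Delta_y\cong\Delta_{xy}$ and $\nabla_x*\nabla_y\cong\nabla_{xy}$ if $|xy|=|x|+|y|$. Moreover $\Delta_s*\nabla_s$ is the unit $\Delta_1$ (see \cite[\S 2]{BBM}).

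A computation of stalks shows that $\Delta_s*\Delta_s$ is an iterated extension of one copy of $\Delta_1$ and shifts of $\Delta_s$. Similarly, $\nabla_s$ is an iterated extension of one copy of $\Delta_s$ and shifts of $\Delta_1$. Hence $\Delta_s*\Delta_x$ is built from one copy of $\Delta_{sx}$ and, only if $sx<x$, shifts of $\Delta_x$. Also $\Delta_x*\nabla_s$ is built from one copy of $\Delta_{xs}$ and, only if $xs>x$, shifts of $\Delta_x$.

We compute $\Delta_{w^{-1}}*\Delta_x*\nabla_w$ in the order given by the shuffle. It is built from one copy of $\Delta_{w^{-1}xw}$ and shifts of objects $\Delta_y$, where $y$ is the end of a walk from $x$ with a stay. By the assumption, such a $y$ differs from $x$. Therefore
\begin{equation}\label{eq:stalk}
 (\Delta_{w^{-1}}*j_{x!}\Ql*\nabla_w)|_{O(x)}\quad\text{is concentrated in degree $0$}.
\end{equation}

We write a point of $\mc{B}^2\times\mc{B}^2$ as $((B,B'),(B_1,B_1'))$. Let $K$ be the tensor product of $\Delta_w$ in the variables $(B,B_1)$ and $\nabla_w$ in the variables $(B',B_1')$. Let $M$ be the pullback of $K$ under $y\mapsto(y,Fy)$. The morphism $G\times\mc{B}\to\mc{B}^2$ sending $(g,B)$ to $g\cdot(B,FB)$ is smooth by Lang's theorem. So smooth base change and the K\"unneth formula give
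\[
 R\Gamma(\mc{B}^2,M)\cong R\Gamma_{\mathrm{c}}(X_w)[l]\otimes R\Gamma(X_w)[l].
\]
By Poincar\'e duality, the claim says that the $G^F$-invariants of this complex lie in degree $0$. It suffices to show the same for $R\Gamma_{\mathrm{c}}(O(x),M)$ for each $x$.

Take $y_0\in O(x)^F$. Its stabilizer $H$ is connected. Let $M_0$ be the pullback of $K$ under $y\mapsto(y,y_0)$. Then $R\Gamma_{\mathrm{c}}(O(x),M_0)$ is the stalk at $y_0$ of the complex in \eqref{eq:stalk}. We define $\varpi\colon G\to O(x)$ by $g\mapsto gy_0$, and $L\colon G\to G$ by $g\mapsto F(g)^{-1}g$. The $G$-equivariance of $K$ gives a $G^F$-equivariant isomorphism $\varpi^*M\cong L^*\varpi^*M_0$. Since $L$ is a $G^F$-torsor, we obtain
\[
 \Hc^*(G,\varpi^*M)^{G^F}\cong\Hc^*(G,\varpi^*M_0).
\]
The two sides are the abutments of Leray spectral sequences with $E_2$-terms
\[
 \Hc^a(O(x),M)^{G^F}\otimes\Hc^b(H)\qquad\text{and}\qquad\Hc^a(O(x),M_0)\otimes\Hc^b(H).
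\]
In each of them, the non-zero term with both $a$ and $b$ minimal survives, and so does the one with both maximal. The second has only $a=0$. Hence the first has only $a=0$.
\end{proof}

\begin{prop}\label{prop:wronskian}
Assume that the class of $c$ is saturated. Then the expression \eqref{eq:word} has a shuffle for which no closed walk has a stay.
\end{prop}
\begin{proof}
We run through the singular $\tau\in(0,1)$ in increasing order. For each $\tau$, we take first the left terms and then the right terms belonging to $\tau$. Fix $\delta>0$ smaller than the distance between any two distinct singular times.

Consider a closed walk starting at $x_0$. At a given stage, let $x$ be the current element, and let $a$ and $a'$ be the products of the left and right terms used so far. We put $u=axa'^{-1}$. Then $|x|$ is the number of walls separating $aA$ and $ua'A$. The element $u$ starts at $x_0$, ends at $cx_0c^{-1}$, and changes only at stays.

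At a stay belonging to $\tau$, let $\alpha$ be the root of the wall crossed by $aA$ or $a'A$, chosen to be positive on the new chamber. There are two possibilities.
\begin{enumerate}
\item[(L)] At a left stay, $u$ becomes $s_\alpha u$. The condition $sx<x$ says that $u^{-1}\alpha$ is positive on $a'A=A(\tau-\delta)$.
\item[(R)] At a right stay, $u$ becomes $us_\alpha$. The condition $xs>x$ says that $u\alpha$ is negative on $aA=A(\tau+\delta)$.
\end{enumerate}
We show by induction on $j$ that every $u$ in the walk stabilizes $\Sigma_j$, and that $\alpha\in\Sigma_j$ at every stay. This is clear for $j=0$, and the case $j=r$ is the claim.

Assume the statement for $j-1$, and write $p=p_j$. We define
\[
 \Omega(u)=\pr{p(t)}{u\dot p(t-\delta)}-\pr{\dot p(t)}{up(t-\delta)} .
\]
This is independent of $t$, since $\ddot p=-\theta_j^2p$. Replacing $t$ by $t+1$, we get $\Omega(cuc^{-1})=\Omega(u)$.

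At a stay we have $\alpha\in\Sigma_{j-1}$. Hence $\pr{\alpha}{p(\tau)}=0$ and $\pr{\alpha}{\dot p(\tau)}\geq0$, with equality only if $\alpha\in\Sigma_j$. Taking $t=\tau$ in case (L) and $t=\tau+\delta$ in case (R), we find
\begin{align*}
 \Omega(s_\alpha u)-\Omega(u)&=\frac{2}{\pr{\alpha}{\alpha}}\pr{\alpha}{\dot p(\tau)}\pr{u^{-1}\alpha}{p(\tau-\delta)},\\
 \Omega(us_\alpha)-\Omega(u)&=\frac{2}{\pr{\alpha}{\alpha}}\pr{\alpha}{\dot p(\tau)}\pr{-u\alpha}{p(\tau+\delta)}.
\end{align*}
The roots $u^{-1}\alpha$ and $-u\alpha$ lie in $\Sigma_{j-1}$. So in each case the last factor is non-negative by (L) or (R), and vanishes only if the root in it lies in $\Sigma_j$.

Thus $\Omega$ never decreases along the walk. It has the same value at both ends, so it is constant. Therefore $\alpha$ or $u^{-1}\alpha$ lies in $\Sigma_j$ at each left stay, and $\alpha$ or $u\alpha$ lies in $\Sigma_j$ at each right stay. It follows that every $u$ lies in $W_jx_0W_j$.

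In particular $cx_0c^{-1}=y_1x_0y_2$ with $y_1,y_2\in W_j$. Put $g=y_1^{-1}c$, so that $gx_0=x_0y_2c$. As $W_j$ fixes $U_j$ pointwise, $g$ acts by $\zeta_j$ on $x_0U_j\subset V_{j-1}\otimes\mathbb{C}$. Since the class is saturated, $g$ has no eigenvalue $\zeta_j$ on $V_j$. On the orthogonal complement of $V_j$, it agrees with $c$. Hence $x_0U_j=U_j$, and $x_0$ stabilizes $\Sigma_j$. Then every $u\in W_jx_0W_j$ stabilizes $\Sigma_j$, and so $\alpha\in\Sigma_j$ at every stay.
\end{proof}

\begin{thm}\label{thm:disj}
If $C$ is saturated and $w\in C_{\min}$, then the $G^F$-modules $\Hc^i(X_w)$ are mutually disjoint.
\end{thm}
\begin{proof}
This holds for one element of $C_{\min}$ by Lemma \ref{lem:min}, Proposition \ref{prop:geom} and Proposition \ref{prop:wronskian}. Since $C$ is elliptic, any two elements of $C_{\min}$ are related by length-preserving cyclic shifts (\cite[Theorem 3.2.7]{GP}). These do not change the $G^F$-modules $\Hc^i(X_w)$ by the proof of \cite[Theorem 1.6]{DL}.
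\end{proof}

\section{Positive classes}\label{sec:pos}

We first describe the character values in types $B_n$ and $D_n$. Put $\kappa=1$ in type $B$ and $\kappa=0$ in type $D$. We draw a bipartition $[\mu,\nu]$ on an abacus with two runners. The beads on the first runner are at $\mu_i-i+1$, and those on the second are at $\nu_i-i+1-\kappa$, for $i\geq1$. The bipartitions of $n$ label $\Irr W(B_n)$, and $[(n),\emptyset]$ is the trivial representation. In type $D$ we use their restrictions.

A move of length $b$ takes a bead from a position $x$ to the empty position $x+b$ on the same runner. Its sign is $(-1)^e$ on the first runner and $-(-1)^e$ on the second, where $e$ is the number of beads jumped over.

Let $\lambda=(\lambda_1\leq\cdots\leq\lambda_k)$ and $t_i=\lambda_1+\cdots+\lambda_i$. A path is a sequence of moves of lengths $\lambda_1,\ldots,\lambda_k$ starting from $[\emptyset,\emptyset]$. If the $i$-th move starts at $x_i$, we put $d_i=t_{i-1}-x_i\geq0$, and call $\sum_id_i$ the lag of the path. For $w$ of minimal length in the elliptic class $\lambda$, the Murnaghan--Nakayama rule for Iwahori--Hecke algebras (\cite{HaRa}, \cite[\S 10.3, \S 10.4]{GP}) reads
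\begin{equation}\label{eq:MN}
 \tr(T_w,E)=\sum_{\text{paths $P$ ending at $E$}}\mathrm{sign}(P)\,q^{|w|-\mathrm{lag}(P)} .
\end{equation}
If $E$ splits in type $D$, its two constituents have the same trace, since the class is stable under the graph automorphism. The paths of lag $0$ end at the trivial representation.

\begin{lem}\label{lem:lag}
Let $m_1$ be the number of parts of $\lambda$ equal to $1$.
\begin{enumerate}
\item In type $B_n$ with $n\geq2$, the smallest positive lag is $k$. The signed sum of the ends of the paths of lag $k$ is
\[
 (m_1-1)[(n-1,1),\emptyset]-m_1[(n-1),(1)]+(-1)^k[\emptyset,(n)]+Z .
\]
Here $Z=0$ unless $\lambda=(1^{k-1},b)$ with $k,b\geq2$. In that case $Z=[(k-1,b),\emptyset]-[(k-1),(b)]$ if $b<k$, and $Z$ has no positive coefficient if $b\geq k$.
\item In type $D_n$ with $n\geq4$, all paths of smallest positive lag have sign $-1$, and one of them ends at $[(n-1),(1)]$ or $[(n-1,1),\emptyset]$.
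\end{enumerate}
\end{lem}
\begin{proof}
Let $i$ be the first index with $d_i>0$. If the highest bead after move $i$ is at $t_i-g$, then $d_{i'}\geq g$ for all $i'>i$.

In type $B$ we have $x_i\leq-1$, so $d_i\geq i$ and $g\geq1$. Hence the lag is at least $k$. Equality requires that $x_i=-1$, that $\lambda_1=\cdots=\lambda_{i-1}=1$, and that $d_{i'}=1$ for $i'>i$. If $i<k$, it also requires $\lambda_i=1$ or $i=1$. This leaves the following cases.
\begin{itemize}
\item Each $i$ with $2\leq i\leq m_1$ gives $[(n-1,1),\emptyset]-[(n-1),(1)]$.
\item The case $i=1$, $\lambda_1=1$ gives $-[(n-1),(1)]+(-1)^k[\emptyset,(n)]$.
\item The case $i=1$, $\lambda_1\geq2$ gives $-[(n-1,1),\emptyset]+(-1)^k[\emptyset,(n)]$.
\item The case $i=k\geq2$, $\lambda_k\geq2$ gives $Z$.
\end{itemize}

In type $D$, the lag is at least $k$ if $i=1$. Equality means that $\lambda_1\geq2$ and that one bead starting at $-1$ makes all the moves. The sign is then $-1$, since $k$ is even. If $i\geq2$, then $x_i\leq0$, $d_i\geq t_{i-1}$ and $g\geq\min(\lambda_i,t_{i-1})$, so the lag is at least $(k-1)\lambda_1$. Equality forces one of the two beads starting at $0$ to move once and the other to move $k-1$ times. The sign is again $-1$. If $\lambda_1=1$, the smallest positive lag is therefore $k-1$, and it is attained at $[(n-1),(1)]$. Otherwise it is $k$, and it is attained at $[(n-1,1),\emptyset]$.
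\end{proof}

\begin{thm}\label{thm:ell}
Every positive class is elliptic.
\end{thm}
\begin{proof}
By \cite[\S 4]{LusPos}, we may assume that $W$ is of classical type. Let $C\neq\{1\}$ be non-elliptic and $w\in C_{\min}$. Then $w$ has minimal length in an elliptic class of a standard parabolic subgroup $W_J\neq W$ (\cite[\S 3.2]{GP}). All components of $W_J$ have type $A$, except possibly one of type $B_m$ with $m\geq2$ or $D_m$ with $m\geq4$.

In a component of type $A$, the element is a Coxeter element $y$. The trace of $T_y$ is $(-1)^iq^{|y|-i}$ on the $i$-th exterior power of the reflection representation, and zero on the other irreducible modules. Together with \eqref{eq:MN}, this shows that $\tr(T_w,E')$ has degree less than $|w|$ for all non-trivial $E'\in\Irr W_J$. Let $|w|-d$ be the largest of these degrees, and $a(E')$ the coefficient of $q^{|w|-d}$ in $\tr(T_w,E')$. Let $\Pi$ be the restriction of $\Ind_{W_J}^W1$ to $W_J$. Then the coefficient of $q^{2|w|-d}$ in $N^w$ is
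\begin{equation}\label{eq:first}
 2\sum_{E'\in\Irr W_J}a(E')\pr{E'}{\Pi}.
\end{equation}
We show that it is negative.

Suppose that $W_J$ has a component of type $A$. Then $d=1$, and $a(E')\leq0$ for all $E'$ by Lemma \ref{lem:lag}. The reflection representation of this component has $a(E')=-1$. It occurs in $\Pi$, because $V$ occurs in $\Ind_{W_J}^W1$.

Suppose that $W_J=W(D_m)$. Then $\Pi$ contains the permutation representation on the signed coordinate vectors, hence both $[(m-1),(1)]$ and $[(m-1,1),\emptyset]$. We conclude by Lemma \ref{lem:lag}.

Suppose that $W_J=W(B_m)$. Then $\Pi$ is a sum of representations $\Pi_j=\Ind_{W(B_{m-j})}^{W(B_m)}1$ with $0\leq j\leq m$, and $\Pi_1$ occurs. The multiplicity of $E'$ in $\Pi_j$ is the number of ways to reach $E'$ from $[(m-j),\emptyset]$ by adding boxes one at a time. The multiplicity of $[(k-1,b),\emptyset]$ is at most $\binom jb$, which is that of $[(k-1),(b)]$. Hence $\pr{Z}{\Pi_j}\leq0$. The pairing of $\Pi_j$ with the other three terms in Lemma \ref{lem:lag} is $-j$ if $j<m$, and $1-m-m_1+(-1)^k\leq0$ if $j=m$. So \eqref{eq:first} is negative.
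\end{proof}

We now make the bipartitions an orthonormal basis of a space over $\mathbb{Q}(q)$. Let $B_{x,b}$ be the operator given by the signed sum of the moves from $x$ to $x+b$, and put $A_b=\sum_xq^xB_{x,b}$. By \eqref{eq:MN}, the vector $\sum_E\tr(T_w,E)E$ is a power of $q$ times $A_{\lambda_k}\cdots A_{\lambda_1}[\emptyset,\emptyset]$.

The class in the next proposition is presumably the one printed as $\Phi_6\Phi_2^3$ in the list for $B_6$ in \cite[\S 4]{LusPos}. We check its positivity directly.

\begin{prop}\label{prop:B6}
For the class $\lambda=(1,1,1,3)$ in type $B_6$, we have
\begin{align*}
 N^w={}&1+16q^8+34q^{12}+8q^{14}+69q^{16}+32q^{18}\\
 &+69q^{20}+8q^{22}+34q^{24}+16q^{28}+q^{36}.
\end{align*}
In particular, this class is positive.
\end{prop}
\begin{proof}
We have $|w|=18$. Put $\xi=A_1^3[\emptyset,\emptyset]$ and $Q=q^2$, and let $A_3^*$ be the adjoint of $A_3$. Then
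\[
 q^{-24}N^w=\pr{A_3\xi}{A_3\xi}=\pr{\xi}{[A_3^*,A_3]\xi}+\pr{A_3^*\xi}{A_3^*\xi}.
\]
For a bipartition $E$ of $3$, let $Y=\{y_1,y_2,y_3\}$ be the multiset of starting points of three moves of length $1$ leading to $E$. The coefficient of $E$ in $\xi$ is $\pm(\dim E)q^{y_1+y_2+y_3}$. If $E$ has $n_x$ beads at $x$, then $[A_3^*,A_3]$ multiplies $E$ by
\[
 \sum_xQ^x(n_x-n_{x+3})=(1+Q^{-1})(1+Q^{-1}+Q^{-2})+(Q-1)(1-Q^{-3})\sum_{y\in Y}Q^y .
\]
The multisets $Y$ are
\[
 \{0,1,2\},\ \{-1,0,1\},\ \{-1,0,0\},\ \{-1,-1,0\},\ \{-2,-1,0\},\ \{-3,-2,-1\},
\]
and the corresponding sums of $(\dim E)^2$ are $1,14,9,9,14,1$. Finally $A_3^*\xi=(q^3-q^{-1}-q^{-5}+q^{-9})[\emptyset,\emptyset]$. Adding these contributions gives the formula.
\end{proof}

\section{Parity conditions}\label{sec:parity}

Let $R_E$ be the almost character of $G^F$ attached to $E\in\Irr W$. The $R_E$ are rational-valued and orthonormal. If $E$ and $E'$ lie in different families, then $R_E$ and $R_{E'}$ have no common constituent (\cite[Theorem 4.23]{LusChar}).

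Let $M_j$ be the alternating sum over $i$ of the parts of weight $j$ of $\Hc^i(X_w)$. Let $\tr_j(E)\in\mathbb{Z}$ be the coefficient of $v^j$ in $\tr(T_w,E)$. By \cite[Chapitre III]{DiMi} and \cite[Chapters 2 and 3]{LusChar}, we have
\begin{equation}\label{eq:weights}
 M_j=\sum_{E\in\Irr W}\tr_j(E)R_E .
\end{equation}
The following lemma refines the observation in \cite[\S 7]{LusPos}.

\begin{lem}\label{lem:bipos}
Assume condition (3) of Theorem \ref{thm:intro}. Then
\[
 \sum_{E\in\mc{F}}\tr_j(E)\tr_{j'}(E)\geq0
\]
for every family $\mc{F}\subset\Irr W$ and all $j,j'$. In particular, $C$ is positive.
\end{lem}
\begin{proof}
By \eqref{eq:weights}, the sum equals $\sum_\rho\pr{M_j}{\rho}\pr{M_{j'}}{\rho}$, where $\rho$ runs over the constituents of the $R_E$ with $E\in\mc{F}$. Since $M_{j'}$ is rational-valued, we may replace the second $\rho$ by its dual. Then each term is non-negative by (3).
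\end{proof}

\begin{prop}\label{prop:conv}
Let $C$ be an elliptic class of type $B_n$ or $D_n$ satisfying condition (3) of Theorem \ref{thm:intro}. Then $C$ is saturated.
\end{prop}
\begin{proof}
Otherwise we can take $b$, $h$ and $s$ violating the condition in Lemma \ref{lem:BD}. In particular $s\geq b$. Let $m$ be the multiplicity of $b$ in $\lambda$. We put $\mathbf{1}_t=[(t),\emptyset]$ and $B_x=B_{x,b}$. Let $\xi$ be the value at $q=1$ of $A_{\lambda_h}\cdots A_{\lambda_1}[\emptyset,\emptyset]$.

Let $\mc{X}$ be the set of $x\in[-b,0]$ such that $x<s-b$ and $\mathbf{1}_{n-b}$ has a bead at $x$. We will show that
\begin{equation}\label{eq:claim}
 \pr{\xi}{B_x\mathbf{1}_{s-b}}\geq0\qquad\text{for $x\in\mc{X}$}.
\end{equation}
First we derive a contradiction from this. The vector $\xi$ is the column of the character table of $W(B_s)$ at a class with no cycle of length $b$. By the ordinary Murnaghan--Nakayama rule, $\sum_{x\in\mathbb{Z}}B_x\mathbf{1}_{s-b}$ is a linear combination of columns at classes with a negative cycle of length $b$. So these two vectors are orthogonal. Only $x\in\mc{X}$ and $x=s-b$ contribute to the sum. We have $B_{s-b}\mathbf{1}_{s-b}=\mathbf{1}_s$, except in type $D$ with $s=b$, where it is $\mathbf{1}_s-[\emptyset,(s)]$. Its pairing with $\xi$ is $1$ in the first case and $1-(-1)^h=2$ in the second. This contradicts \eqref{eq:claim}.

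It remains to prove \eqref{eq:claim}. Fix $x\in\mc{X}$. Let $S_t$ be the multiset of the positions of the beads of $\mathbf{1}_t$, and let $S'_t$ be obtained from $S_{t-b}$ by replacing one $x$ by $x+b$. The bipartitions with multiset $S_n'$ give a family $\mc{F}$ (\cite[4.5, 4.6]{LusChar}). They have a unique highest bead, at $n-b\geq s>x+b$. In type $D$ they therefore do not split, and each member of $\mc{F}$ has exactly one label with this bead on the first runner.

Consider a path ending with the multiset $S_n'$. We claim that the multiset after move $i$ is $S_{t_i}$ or $S'_{t_i}$ for $h\leq i\leq k$, and argue by descending induction. Let $i>h$, so that $\lambda_i\geq b$. In $S'_{t_i}$, all positions below $x$ are full, and all beads but the highest are at positions at most $x+b$. So either move $i$ ends at the highest bead, or $\lambda_i=b$ and it goes from $x$ to $x+b$. The previous multiset is then $S'_{t_{i-1}}$ or $S_{t_{i-1}}$ respectively. In $S_{t_i}$, move $i$ must end at the highest bead, and the previous multiset is $S_{t_{i-1}}$. This proves the claim, and shows that there are two kinds of paths.
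\begin{enumerate}
\item[(I)] The multiset after move $h$ is $S_s$. Then $d_1=\cdots=d_h=0$. One of the $m$ moves of length $b$ starts at $x$. The other moves after move $h$ carry the highest bead from $s$ to $n-b$, with lengths $\lambda_{h+2},\ldots,\lambda_k$.
\item[(II)] The multiset after move $h$ is $S'_s$. Then move $h+1$ goes from $s-b$ to $s$, and the remaining moves carry this bead to $n-b$ as in (I).
\end{enumerate}
All paths of kind (I) have the same lag $d$. A path of kind (II) has lag
\[
 d+\sum_{i\leq h}d_i-(s-b-x).
\]
The $i$-th move increases the square of the position of its bead by $2\lambda_ix_i+\lambda_i^2$. Hence $\sum_i\lambda_ix_i$ depends only on the final multiset. For a path of kind (II), this gives
\[
 \sum_{i\leq h}\lambda_id_i=b(s-b-x)>0 .
\]
Since $\lambda_i<b$ and $d_i\geq0$ for $i\leq h$, its lag is strictly greater than $d$.

We apply Lemma \ref{lem:bipos} with $j=2(|w|-d)$, and sum over $j'<j$. By \eqref{eq:MN}, the signed sum of the ends of the paths of kind (I) pairs non-negatively with that of kind (II). Here it suffices to count the ends with highest bead on the first runner: in type $B$ all ends of kind (I) are of this form, and in type $D$ these ends label $\mc{F}$.

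The first sum is then $mB_x\mathbf{1}_{n-b}$. The second is the part with multiset $S_n'$ of $e\xi$, where $e$ is the signed move from $s-b$ to $n-b$ on the first runner. The adjoint $e^*$ commutes with $B_x$, because $x\neq s-b$ and $x+b\neq n-b$. Therefore
\[
 0\leq\pr{e\xi}{B_x\mathbf{1}_{n-b}}=\pr{\xi}{B_xe^*\mathbf{1}_{n-b}}=\pr{\xi}{B_x\mathbf{1}_{s-b}},
\]
which is \eqref{eq:claim}.
\end{proof}

\begin{thm}\label{thm:main}
Let $C\neq\{1\}$ and $w\in C_{\min}$. Then the conditions (1), (2), (3) and (4) of Theorem \ref{thm:intro} are equivalent.
\end{thm}
\begin{proof}
Condition (4) implies (1) by Theorem \ref{thm:disj}, and (1) implies (2).

Assume (2). Suppose that an irreducible representation $\rho$ occurs in degree $i$ and that its dual occurs in degree $i'$. Their multiplicities in $\sum_a(-1)^a\Hc^a(X_w)$ are then non-zero, with signs $(-1)^i$ and $(-1)^{i'}$. These multiplicities are equal, because this virtual character is rational-valued. Hence (3) holds.

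Assume (3). Then $C$ is positive by Lemma \ref{lem:bipos}, and elliptic by Theorem \ref{thm:ell}. In type $A$ it is the Coxeter class, which is regular. In the exceptional types it is regular or appears in \eqref{eq:list}. So (4) follows from Lemma \ref{lem:exc} in these cases, and from Proposition \ref{prop:conv} in the others.
\end{proof}

\begin{cor}\label{cor:conj}
In types $A$, $E$, $F$ and $G$, every positive class satisfies (1), (2) and (3). The positive class $(1,1,1,3)$ of type $B_6$ satisfies none of them.
\end{cor}
\begin{proof}
In the first case a positive class is saturated by Theorem \ref{thm:ell}, the list \eqref{eq:list} and Lemma \ref{lem:exc}. The class $(1,1,1,3)$ is positive by Proposition \ref{prop:B6}, and is not saturated by Lemma \ref{lem:BD}. Both claims now follow from Theorem \ref{thm:main}.
\end{proof}

\begin{rem}
The failure in type $B_6$ is visible on the family consisting of $[(3),(3)]$, $[(3,3),\emptyset]$ and $[(2),(4)]$. The traces of $T_w$ are $-q^{14}-q^{12}$, $q^{14}-2q^{12}$ and $3q^{12}$. So the sum in Lemma \ref{lem:bipos} is $-1$ for $(j,j')=(28,24)$.
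\end{rem}

\begin{rem}
Saturated classes are positive by Theorem \ref{thm:main} and Lemma \ref{lem:bipos}. This explains the entries of \eqref{eq:list} without a computer. We have not classified the positive classes of types $B$ and $D$ which are not saturated, and we do not know whether there is one in type $D$.
\end{rem}

\end{document}
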